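\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[An explicit quadratic bound for torsion primes]{An explicit quadratic bound for torsion primes of elliptic curves over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be an elliptic curve over a number field $K$ of degree $d$. We prove that every prime dividing the order of $E(K)_{\mathrm{tors}}$ is at most $100d^2$. This is smaller than Oesterl\'e's bound $(3^{d/2}+1)^2$ for every $d\geq 8$. Combined with the global method of Derickx and Najman and a computation of Derickx and Stoll, it shows that in each degree $d\leq 44$ every torsion prime is less than $41\sqrt d$ or belongs to a known list of at most $96$ primes.

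The proof of the bound uses Kato's theorem to obtain a linear relation between the N\'eron--Tate pairings of the conjugates of a point on $X_1(p)$ and their Hecke translates. We estimate these pairings with a determinant of theta functions.
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over a number field $K$ of degree $d$. The torsion subgroup of $E(K)$ is finite, and one would like to know which groups occur for a given $d$. The answer is due to Mazur \cite{Mazur} for $d=1$, to Kenku--Momose \cite{KenkuMomose} and Kamienny \cite{Kamienny} for $d=2$, to Derickx, Etropolski, van Hoeij, Morrow and Zureick-Brown \cite{Cubic} for $d=3$, and to Derickx and Najman \cite{DN} for $d=4$. Najman \cite{Najman5,Najman6} has recently treated $d=5$ and $d=6$.

Each of these classifications starts from the set $S(d)$ of primes that occur as the order of a torsion point in degree $d$. Merel \cite{Merel} proved that $S(d)$ is finite, and Oesterl\'e showed that its elements are at most $(3^{d/2}+1)^2$; see \cite[Section 6]{DKSS}. The set itself has been determined for $d\leq 8$ \cite{DKSS,Khawaja} by ruling out the remaining primes below this bound, a task that grows exponentially with $d$. Our main result replaces it by a bound of practical size.

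\begin{theorem}\label{main}
Let $E$ be an elliptic curve over a number field $K$ of degree $d$. If $E(K)$ contains a point of prime order $p$, then
\[ p\leq 100\,d^2 . \]
\end{theorem}

For $d=20$, for example, this gives $40\,000$ in place of about $3.5\cdot 10^9$.

Derickx and Stoll \cite{DS} have listed the primes $p<200\,000$ for which some newform of weight $2$, level $p$ and nontrivial character has $L(f,1)=0$. Call this set $\mathcal E$; it has at most $96$ elements. Oesterl\'e's bound lies in the range of their computation for $d\leq 11$, and ours does so for $d\leq 44$. This has the following consequence.

\begin{corollary}\label{cor44}
If $d\leq 44$ and $p\in S(d)$, then $p<41\sqrt d$ or $p\in\mathcal E$.
\end{corollary}

Theorem \ref{main} falls short of the expected answer, which is linear in $d$. Under conjectures on analytic ranks, it is shown in \cite{DS} that $p\leq 3d+1$ for large $d$. The theorem also concerns only points of prime order.

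Among unconditional results, Hindry and Silverman \cite{HS} bound the torsion by $O(d\log d)$ when the $j$-invariant is integral, and Yap \cite{Yap} has given a new proof of Merel's theorem. As reported in \cite[Section 1.4]{Turcas}, Alp\"oge has announced a solution of Serre's uniformity question that would give $p\leq 2^{2^{2^{20}}}d^4$ for curves without complex multiplication. That announcement omits the proofs, and we make no use of it.

The exponential in Oesterl\'e's bound comes from the Hasse bound at a small prime, which is needed to make a point reduce to a cusp. We work with heights instead. The strategy is that of Dem'janenko and Manin \cite{Manin}: a point of large height is incompatible with a quotient of the Jacobian of rank $0$. The closest earlier work is Parent's \cite{Parent}, which bounds the heights of quadratic points on $X_0(p)$ using the winding quotient and Mumford's inequality \cite{Mumford}. Playing an upper bound for the height against a lower bound is the method of Bilu and Parent \cite{BP}.

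\subsection{Overview}
Suppose that $x_1,\dots,x_d$ are the conjugates of a non-cuspidal point of $X_1(p)$, with $p>100d^2$, and write $\pair{\cdot}{\cdot}$ for the N\'eron--Tate pairing. Kato's theorem gives
\[ \sum_{i,j}\ \sum_{\nu\geq1}\frac{W(\nu)}{\nu}\pair{T_\nu x_i}{x_j}=0 \]
for an explicit weight $W\geq0$. The $d$ terms with $i=j$ and $\nu=1$ contribute almost $d\alpha$, where $\alpha=\pair{x_1}{x_1}>0$. We show that for each pair $(i,j)$ the other terms add up to at least $-9.7\alpha/\sqrt p$, which is a contradiction.

Section \ref{sec:aux} constructs $W$ and proves an explicit form of Mumford's inequality. Together these control the large values of $\nu$. Section \ref{sec:height} shows that a counterexample has height at least $p^{3/2}$, so that all error terms are small. Section \ref{sec:pairs} treats the small values of $\nu$. Its main tool is an interpolation determinant in the sense of Laurent \cite{Laurent}, taken on a product of two elliptic curves as in the work of Masser and W\"ustholz \cite{MW}. The resulting estimate is an arithmetic analogue of the bounds for intersections with the diagonal in \cite{HT,BT}. Theorem \ref{main} is proved in Section \ref{sec:proof} and Corollary \ref{cor44} in Section \ref{sec:44}.

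The numerical inequalities below can be checked by hand. We rely on computer calculations only through the cited determination of $S(d)$ for $d\leq7$ and, in Corollary \ref{cor44}, through the list $\mathcal E$.

\section{Conventions and notation}

Except in Sections \ref{sec:previous}, \ref{sec:proof} and \ref{sec:44}, $p$ is a prime larger than $6400$. Thus $\sqrt p>80$ and $\log p>8.76$. We write $e(z)=e^{2\pi i z}$ and $\Lambda_\tau=\Z+\Z\tau$, and $\sigma(\nu)$ is the sum of the divisors of $\nu$.

\subsection{Heights}
A sum $\sum_v$ runs over the places of a number field $F$ over which everything is defined. It always carries the weights $[F_v:\Q_v]/[F:\Q]$, and $|\cdot|_v$ extends a standard absolute value of $\Q$.

Let $E/F$ be an elliptic curve. For finite $v$ put $h_v=\log^+|j(E)|_v$. For infinite $v$ write $E\cong\C/\Lambda_\tau$ with $\tau$ in the standard fundamental domain, and put
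\[ Y_v=\im\tau,\qquad h_v=-\log\big(|\Delta(\tau)|\,Y_v^6\big),\qquad \Delta=\eta^{24}. \]
Up to an absolute additive constant, $h(E)=\sum_v h_v$ is $12$ times the stable Faltings height. Hence, by \cite[Lemma 5]{Faltings}, an isogeny $E\to E'$ of degree $\nu$ gives
\begin{equation}\label{isog}
h(E')\leq h(E)+6\log\nu .
\end{equation}

\begin{lemma}\label{elementary}
At an infinite place we have $6\leq h_v\leq\log^+|j|_v+9$, and
\[ 2\pi Y_v\leq 1.01h_v+23,\qquad 6\log^+Y_v\leq 0.01h_v+22,\qquad Y_v\leq h_v . \]
\end{lemma}
\begin{proof}
The product expansion of $\Delta$ gives $|h_v-2\pi Y_v+6\log Y_v|\leq0.11$. Now use $Y_v\geq\sqrt3/2$, the inequality $6\log Y\leq0.06Y+21.7$, and the bound $e^{2\pi Y_v}\leq|j|_v+2079$ of \cite[Lemma 1]{BMZ}.
\end{proof}

\subsection{The modular curve and its cusps}\label{sec:curve}
Let $X=X_1(p)$ be the curve over $\Q$ classifying pairs $(E,P)$, let $J$ be its Jacobian, and let $\Gamma=\Gamma_1(p)$. The point $\tau\in\HH$ corresponds to $(\C/\Lambda_\tau,1/p)$. The map $j$ has degree $n=(p^2-1)/2$. For $x=(E,P)$ we write $h(x)=h(E)$.

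We use the following facts from \cite[Chapter V]{DR} and \cite[Chapter 13]{KM}. Consider generalized elliptic curves with a section that has order $p$ in every fibre and whose multiples meet every component. They are classified by a smooth curve $\mathcal X$ over $\Z$, which is proper over $\Z[1/p]$. Over $\Z_p[\zeta_p]$, the curve $\mathcal X$ is open in a semistable model of $X$. The special fibre of that model consists of two Igusa curves crossing at the supersingular points, and each node has thickness at most $6$. The fibre of $\mathcal X$ is one of the two components with the nodes removed.

We say that a non-cuspidal $x\in X(\Qbar)$ is \emph{\'etale at $p$} if it extends to a point of $\mathcal X$ at all places above $p$. This means that $P$ does not lie in the formal group of the semistable model of $E$ at these places. The property is preserved by isogenies of degree prime to $p$.

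The cusps have width $p$ or $1$. At a finite place, the points of $\mathcal X$ reducing to a given cusp are
\[ (\mathbb G_m/s^{p\Z},\,s^a)\qquad\text{or}\qquad(\mathbb G_m/s^{\Z},\,\zeta_p^a), \]
according to the width. Here $a$ is fixed, $|s|_v<1$, and $s$ is a local coordinate on $\mathcal X$. We put $\kappa_v(x)=-\log|s|_v$ for such a point, and $\kappa_v(x)=0$ if $x$ does not reduce to a cusp.

Over $\C$, each $\mathfrak a\in\mathbb P^1(\Q)$ gives a coordinate $z_{\mathfrak a}$ on $\HH$ in which $\mathfrak a=\infty$ and the stabilizer of $\mathfrak a$ is generated by $z_{\mathfrak a}\mapsto z_{\mathfrak a}+1$. Put $t(z)=\max_{\mathfrak a}\im z_{\mathfrak a}$ and $\kappa_v(x)=2\pi t(x)$. Note that $t(x)\leq Y_v$. For $\mathfrak a\neq\mathfrak b$ we have $\im z_{\mathfrak a}\im z_{\mathfrak b}\leq1/p$, so the horoballs $\im z_{\mathfrak a}>1/80$ are disjoint.

For $x$ \'etale at $p$ let $\kappa(x)=\sum_v\kappa_v(x)$. At a finite place, $(p+1)\kappa_v=h_v(E)+h_v(E/\langle P\rangle)$. At an infinite place, these two curves have period ratios with imaginary parts $t$ and $pt$, in some order. So Lemma \ref{elementary} and \eqref{isog} give
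\begin{equation}\label{kappa}
(p+1)\kappa(x)\leq 1.01\big(2h(x)+6\log p\big)+46 .
\end{equation}

\subsection{Hecke operators and the height pairing}
For $\nu\geq1$ let $T_\nu(E,P)=\sum_C(E/C,P\bmod C)$, where $C$ runs over the subgroups of order $\nu$ not containing $P$. There are at most $\sigma(\nu)$ terms. These correspondences generate the Hecke algebra $\mathbb T\subset\operatorname{End}_\Q J$. For every linear form $\lambda\colon\mathbb T\to\C$, the series $\sum\lambda(T_\nu)q^\nu$ lies in $S_2(\Gamma)$.

Let $[x]\in J(\Qbar)\otimes\R$ be the class of $x$ minus a cusp. By the Manin--Drinfeld theorem it does not depend on the cusp, it is compatible with the $T_\nu$, and it equals the class of $x-\frac1nj^*(b)$ for every $b$. We write $\pair xy$ for the N\'eron--Tate pairing of $[x]$ and $[y]$, and extend this bilinearly to divisors. The normalization is as follows. Disjoint divisors $A,B$ of degree $0$ pair to $-\sum_vg_v(A,B)$, where $g_v$ is the N\'eron symbol with $g_v(\operatorname{div}f,B)=-\log|f(B)|_v$; see \cite{Gross}.

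\section{Previous results}\label{sec:previous}

\begin{theorem}[\cite{DKSS} and the references there]\label{small}
For $d\leq7$, the elements of $S(d)$ are at most $37$.
\end{theorem}

\begin{theorem}[Kato {\cite[Corollary 14.3]{Kato}}]\label{kato}
Let $f\in S_2(\Gamma_1(p))$ be a newform with $L(f,1)\neq0$, and let $A_f$ be the corresponding quotient of $J_1(p)$. Then $A_f(\Q)$ is finite.
\end{theorem}

This formulation uses Shimura's theorem \cite{Shimura} that the condition $L(f,1)\neq0$ is invariant under Galois conjugation of $f$. We apply it in the following form.

\begin{corollary}\label{vanishing}
Let $D$ be a divisor on $X$ defined over $\Q$. The cusp form $F_D=\sum_\nu\pair{T_\nu D}{D}q^\nu$ satisfies $L(F_D,1)=0$.
\end{corollary}
\begin{proof}
The level is prime, so $\mathbb T\otimes\Q$ is a product of fields indexed by the Galois orbits of newforms. The factors with $L(f,1)\neq0$ annihilate $J(\Q)\otimes\Q$. Hence $F_D$ is a linear combination of newforms with $L(f,1)=0$.
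\end{proof}

The next result is the global method, in the special case needed for Corollary \ref{cor44}.

\begin{proposition}[{\cite[Proposition 4.3]{DN}}]\label{global}
Let $p\geq5$ be prime, and let $\langle a\rangle$ be a diamond operator such that $(\langle a\rangle-1)J_1(p)(\Q)$ is finite. If $8d<325(p^2-1)/2^{16}$, then every effective rational divisor of degree $d$ on $X_1(p)$ that contains no cusp is a sum of orbits of $\langle a\rangle$.
\end{proposition}

\section{Auxiliary results}\label{sec:aux}

\subsection{A summation formula}
With $J_2$ the Bessel function, define
\[ W(u)=\Big(\frac{8J_2(z)}{z^2}\Big)^2,\qquad z=2\pi\sqrt{u/p}. \]
This is the square of the normalized Fourier transform of a ball in $\R^4$. Band-limited weights of this kind are familiar from the linear programming bounds for sphere packings \cite{CE}. We have $0\leq W\leq1$ and $W(u)\geq1-z^2/6$, so $W(1)\geq0.998$. The bound $|J_2(z)|\leq z^{-1/3}$ of \cite{Landau} gives
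\begin{equation}\label{decay}
W(u)\leq0.013\,(p/u)^{7/3}.
\end{equation}

\begin{lemma}\label{summation}
For every $F=\sum a_\nu q^\nu\in S_2(\Gamma)$ we have
\[ \sum_\nu a_\nu W(\nu)=0,\qquad \sum_\nu\frac{a_\nu}{\nu}W(\nu)=L(F,1). \]
Moreover,
\[ \sum_\nu\sigma(\nu)W(\nu)\leq\frac{p^2}{3\pi^2},\qquad \sum_\nu\sigma(\nu)W(\nu)\log\nu\leq\frac{5p^2\log p}{3\pi^2}. \]
\end{lemma}
\begin{proof}
Write $p^{-1}\tau^{-2}F(-1/p\tau)=\sum b_\nu q^\nu$ and $r_\nu=(2\nu/\sqrt p)^{1/2}$. For a Gaussian $\phi(x)=e^{\pi i\tau|x|^2}$ on $\R^4$, the definition of the $b_\nu$ says that
\[ \sum a_\nu\phi(r_\nu)=-\sum b_\nu\widehat\phi(r_\nu). \]
The Gaussians span a dense subspace of the radial Schwartz functions \cite[Lemma 2.2]{CKMRV}, so the identity holds for all such functions.

Put $z_\nu=2\pi\sqrt{\nu/p}=\pi r_1r_\nu$. Let $\psi$ be an even Schwartz function on $\R$ of exponential type less than $2$. By the Paley--Wiener theorem, the Fourier transform of $\psi(\pi r_1|x|)$ is supported in $|\xi|<r_1$. Hence $\sum a_\nu\psi(z_\nu)=0$. Applying this to $\psi'(cz)/z$ shows that $\sum a_\nu\nu^{-1}\psi(cz_\nu)$ is constant for $0<c\leq1$. By Mellin inversion, its limit as $c\to0$ is $\psi(0)L(F,1)$.

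The function $\psi_0(z)=(8J_2(z)/z^2)^2$ has type $2$ and is $O(|z|^{-5})$. It is the limit of the functions $\psi_0((1-\epsilon)z)\chi(\epsilon z)$, where $\chi$ is an even Schwartz function of type at most $1$ with $\chi(0)=1$. Since $a_\nu=O(\nu)$, the first two formulas follow by dominated convergence.

The same argument applied to the transformation law of $E_2$ gives
\[ \sum\sigma(\nu)W(\nu)=\frac{\pi^2}{6}\int_0^\infty uW(u)\,du-\frac12\int_0^\infty W(u)\,du+\frac1{24}. \]
The first integral equals $2p^2/\pi^4$, because $\int_0^\infty J_2(z)^2\,dz/z=1/4$. The second exceeds $1/12$. This proves the third formula.

In the last sum, the terms with $\nu\leq p^4$ contribute at most $4p^2\log p/(3\pi^2)$. For the others use $\sigma(\nu)\log\nu\leq\nu(1+\log\nu)\log\nu\leq22\nu^{7/6}$ and \eqref{decay}. They contribute at most $2p^{5/3}\leq p^2\log p/(3\pi^2)$.
\end{proof}

\subsection{The Green's function}
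The surface $\Gamma\backslash\HH$ has hyperbolic area $\pi n/3$. Let $\nabla^2$ be its Laplacian, and let $G(z,w)$ be the kernel of $2\pi(-\nabla^2)^{-1}$ on the orthogonal complement of the constants. Thus $G(z,\cdot)$ is square integrable and has mean zero. It has the singularity $-\log\rho$ at $z$, where $\rho$ denotes the distance on $\Gamma\backslash\HH$, and elsewhere it satisfies $\nabla^2G=6/n$. Near a cusp, $G(z,\cdot)+\frac6n\log t$ is harmonic and square integrable, and hence bounded.

\begin{lemma}\label{green}
For distinct points $z,w\in\Gamma\backslash\HH$ at distance $\rho$,
\begin{align*}
G(z,w)&\geq-\frac1n\big(68\log p+6\log^+4t(z)+6\log^+4t(w)\big),\\
G(z,w)&\leq2\pi\min\big(t(z),t(w)\big)+\log^+(1/\rho)+18 .
\end{align*}
\end{lemma}
\begin{proof}
The operator $\Pi=2(2-\nabla^2)^{-1}$ fixes the constants and has the positive kernel
\[ \Pi(z,w)=\frac1\pi\sum_{\gamma\in\Gamma}Q_1\big(\cosh\operatorname{dist}(z,\gamma w)\big), \]
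where $Q_1$ is the Legendre function of the second kind. By Selberg's bound $3/16$ \cite{Selberg}, $\Pi$ has norm at most $32/35$ on the complement of the constants. Summing a geometric series gives
\[ G=\sum_{k\geq1}\big(\pi\Pi^k-3/n\big). \]
We will use the formulas
\[ \int_\HH Q_1=\pi,\qquad\int_\HH Q_1^2=\frac{2\pi}{3}\Big(\frac{\pi^2}{6}-1\Big)\leq(0.37\pi)^2, \]
and the bound $Q_1(\cosh\rho)\leq\log\coth(\rho/2)\leq\log^+(1/\rho)+0.78$.

Call $w$ \emph{thick} if $t(w)\leq1/4$, and define $r$ by $\cosh r=2$. A nontrivial element of $\Gamma$ is parabolic or has trace of absolute value at least $p-2$. Hence for thick $w$ the balls of radius $r$ about the points $\gamma w$ are disjoint. Each has area $2\pi$. Since $Q_1$ is subharmonic away from its pole, the mean value inequality bounds the sum over all $\gamma w$ but the nearest. We get
\begin{equation}\label{Pi}
\pi\Pi(z,w)\leq Q_1(\cosh\rho)+1/2 .
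\end{equation}
Multiply by $\Pi(z,w)$ and integrate over $z$. The $L^2$ norm $N$ of $\Pi(\cdot,w)$ then satisfies $N^2\leq0.37N+1/(2\pi)$, so $N^2\leq0.4$. For thick $z,w$ and $k\geq2$ it follows that
\[ |\pi\Pi^k(z,w)-3/n|\leq0.4\pi\,(32/35)^{k-2}. \]
These bounds add up to less than $14.7$. With \eqref{Pi} we obtain
\begin{equation}\label{thick}
G(z,w)\leq\log^+(1/\rho)+16\qquad(z,w\text{ thick}).
\end{equation}
If we use $\Pi^k\geq0$ for $k\leq\lceil11.2\log n\rceil+1$ instead, we obtain
\[ nG(z,w)\geq-33.6\log n-21\geq-68\log p\qquad(z,w\text{ thick}). \]

Each component $U$ of $\{t>1/4\}$ is a punctured disc with coordinate $q=e(z_{\mathfrak a})$. The minimum principle for $G+\frac6n\log4t$ on $U$, applied in each variable in turn, gives the general lower bound.

For the upper bound, let $U'\supset U$ be the component of $\{t>1/12\}$. Let $z$ be thick and $w\in\partial U$. If $z\notin U'$, then $\rho>1$ and $G(z,w)\leq16$. If $z\in U'$, then $|q(z)-q(w)|\leq2\min(1,\rho)$, since $q$ is $1$-Lipschitz for the hyperbolic metric. In that case \eqref{thick} gives
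\begin{equation}\label{cuspbound}
G(z,w)+\log|q(z)-q(w)|\leq16+\log2 .
\end{equation}
Apply the maximum principle in each variable in turn. For any pair that is not covered by \eqref{thick}, we find that either $G(z,w)\leq16$, or one point lies in some $U$, the other lies in $U'$, and \eqref{cuspbound} holds.

In the latter case $|q(z)-q(w)|=e^{-2\pi\min(t(z),t(w))}|1-e(u)|$, where $\im u\geq0$, $|\re u|\leq1/2$ and $|u|\geq\rho/\sqrt{48}$. Separating the cases $\im u\geq0.12$ and $\im u<0.12$ gives
\[ |1-e(u)|\geq\min(1/2,\,2.7|u|)\geq\min(1,\rho)/3 . \]
The claim follows, since $16+\log6<18$.
\end{proof}

\subsection{Mumford's inequality}
Let $x\neq y$ be non-cuspidal points of $X(\Qbar)$, with $y$ \'etale at $p$. For infinite $v$ put $i_v(x,y)=G(x,y)$. For finite $v$ put $i_v(x,y)=0$, unless $x$ has the same reduction on $\mathcal X$ as $y$. In that case put $i_v(x,y)=-\log|s(x)-s(y)|_v>0$, where $s$ is a local coordinate on $\mathcal X$. Part a) of the next proposition is a decomposition of the type used in \cite{GZ}, and part b) is an explicit form of \cite{Mumford}.

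\begin{proposition}\label{pairing}
With this notation the following hold.
\begin{itemize}
\item[a)] $\displaystyle\pair xy=\frac{h(x)+h(y)}{n}-\sum_vi_v(x,y)+\varepsilon$, where $\displaystyle|\varepsilon|\leq\frac{4\log p}{n}$.
\item[b)] $\displaystyle\pair xy\leq\frac{1.01\,(h(x)+h(y))+80\log p}{n}$.
\item[c)] If $j(y)\neq0,1728$, then $\pair yy\geq h(y)/6-\kappa(y)-20$.
\end{itemize}
\end{proposition}
\begin{proof}
For distinct $j$-invariants $a,b$ put
\[ k_v(a,b)=-\log|a-b|_v+h_v(a)+h_v(b), \]
so that $\sum_vk_v(a,b)=h(a)+h(b)$. Let $b,b'$ be roots of unity of large distinct orders prime to $p$. At each place above $p$ their reductions are then ordinary, distinct, and different from those of $j(x)$ and $j(y)$. Put $A=x-\frac1nj^*(b)$ and $B=y-\frac1nj^*(b')$, and define $\varepsilon_v$ by
\[ g_v(A,B)=i_v(x,y)-\tfrac1n\big(k_v(j(x),b')+k_v(b,j(y))-k_v(b,b')\big)+\varepsilon_v . \]
To prove a) we must bound the $\varepsilon_v$. For finite $v\nmid p$, the projection formula for $j$ gives $\varepsilon_v=0$.

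For $v\mid p$ the three terms $k_v$ vanish, and $\varepsilon_v$ is the vertical correction on a regular semistable model. The closure of $B$ has degrees $\pm1/(p+1)$ on the two Igusa curves and degree $0$ on all other components. The correction is therefore the value on $A$ of the potential of a current $1/(p+1)$ flowing between two vertices of the dual graph. When $v(p)=1$, a path of length at most $6/(p-1)$ joins these vertices. The potential thus varies by at most $6/(p^2-1)$, and $|\varepsilon_v|\leq3\log p/n$.

For infinite $v$, the sum of $G(x,\cdot)$ over $j^*(j(\tau))$ and the function $k_v(j(x),j(\tau))$ have the same Laplacian and singularities in $\tau$. Both are square integrable, and the first has mean zero. So they differ by the mean $c$ of the second, and $\varepsilon_v=c/n$. By symmetry $c$ is an absolute constant. Letting $j(x)\to\infty$ and using Jensen's formula gives
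\[ c=\lim_{Y\to\infty}\Big(\frac3\pi\int\big(h_\infty(\tau)-2\pi\max(0,\im\tau-Y)\big)\,d\mu-6\log Y\Big), \]
where $\mu$ is the hyperbolic measure on the fundamental domain. Inserting the estimate for $h_\infty$ from the proof of Lemma \ref{elementary} gives $0<c<2$. This proves a).

For b), drop the finite places and use Lemma \ref{green}. By Lemma \ref{elementary} we have $6\log^+4t\leq0.01h_v+31$, and finally $72\log p+62\leq80\log p$.

For c) put $\xi=j-j(y)$, a uniformizer at $y$. By \cite[Section 5]{Gross}, formula a) holds for $x=y$ if $i_v(y,y)$ is defined as the limit of $i_v(x,y)+\log|\xi(x)|_v$ as $x\to y$. Write $d\xi=f\,dq/q$, where $f$ has weight $2$. Let $\|f\|_v$ be the norm of $f$ at $y$. It is $|f(\tau)|\im\tau$ at an infinite place, and is taken with respect to a generator of the differentials on the semistable model at a finite place. The product formula for $f^6/\Delta$ gives $\sum_v\log\|f\|_v=-h(y)/6$.

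The Kodaira--Spencer map $\omega^2\to\Omega^1_{\mathcal X}(\text{cusps})$ is defined over $\Z$. Hence $i_v(y,y)\leq\log\|f\|_v+\kappa_v(y)$ for finite $v$. For infinite $v$ we have $|\xi(x)|\sim2\pi\|f\|_v\,\rho$, so Lemma \ref{green} gives
\[ i_v(y,y)\leq\log\|f\|_v+\kappa_v(y)+18+\log2\pi . \]
Summing over $v$ proves c).
\end{proof}

\section{The height of a counterexample}\label{sec:height}

In this section and the next, $x_1=(E,P)$ is a non-cuspidal point of $X$ whose residue field $K$ has degree $d$, and we assume that
\begin{equation}\label{assume}
p>100d^2,\qquad p>6400 .
\end{equation}
Let $x_1,\dots,x_d$ be its conjugates. They have the same values $h=h(x_i)$, $\kappa=\kappa(x_i)$ and $\alpha=\pair{x_i}{x_i}$.

At a place above $p$, the curve $E$ becomes semistable over a field with absolute ramification index at most $6d<p-1$. The formal group has no $p$-torsion over such a field \cite[IV.6.1]{Silverman1}. So the $x_i$ are \'etale at $p$.

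The proof of the next proposition follows the Fourier averaging method of Hindry and Silverman \cite{HS88,HS}, with the smoothing introduced by Elkies.

\begin{proposition}\label{large}
The $j$-invariant of $E$ is not integral, and $h\geq p^{3/2}$.
\end{proposition}
\begin{proof}
Let $\lambda_v$ be the N\'eron functions of $E/K$ \cite[Chapter VI]{Silverman2}. Then $\sum_v\lambda_v(aP)=0$ for $p\nmid a$. We bound each $\lambda_v(aP)$ from below using an even function $\mu_v(a)=\sum_{b\bmod p}c_v(b)e(ab/p)$ with all $c_v(b)\geq0$.

Let $v$ be finite. Call $v$ \emph{wide} if $|j|_v>1$ and, in the Tate uniformization, $P$ has a parameter $u$ with $|u|_v=|q|_v^{b_v/p}$ and $p\nmid b_v$. If $v$ is not wide, then $\lambda_v(aP)\geq0$ and we take $\mu_v=0$. If $v$ is wide, then
\[ \lambda_v(aP)\geq\mu_v(a):=h_v\sum_{k\neq0}\frac{e(kab_v/p)}{4\pi^2k^2},\qquad\mu_v(0)=\frac{h_v}{12}. \]

Let $v$ be infinite, and put $Y=Y_v$. For $\epsilon>0$ define
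\[ \lambda^\epsilon(z)=\sum_{0\neq\omega\in\Lambda_\tau}\frac{Y}{2\pi|\omega|^2}\,e^{-\epsilon|\omega|^2/Y}\,e\big(\im(\bar\omega z)/Y\big). \]
Away from the origin this tends to $\lambda_v$ as $\epsilon\to0$. The heat kernel is positive, so $\partial_\epsilon\lambda^\epsilon\leq1/(2\pi)$. Take $\mu_v(a)=\lambda^{1/p}(aP)$. Then $\lambda_v(aP)\geq\mu_v(a)-1/(2\pi p)$. Summing over $\omega=k\tau+l$, first in $l$, gives
\[ \mu_v(0)\leq\frac{\pi Y}{6}+\frac1\pi\sum_{k\geq1}\Big(\frac1{k^2Y}+\frac\pi k\Big)e^{-k^2Y/p}\leq\frac{\pi Y}{6}+\frac{\log p}{2}+2 . \]

Now multiply $\sum_v\lambda_v(aP)=0$ by $1+\cos(2\pi ab/p)$ and sum over $a\not\equiv0$. For every $b$ we get
\begin{equation}\label{fourier}
p\sum_vc_v(b)\leq\frac16\Big(\sum_{v\text{ wide}}h_v+\sum_{v\mid\infty}2\pi Y_v\Big)+\log p+5 .
\end{equation}

Suppose that no place is wide. Choose an infinite $v$ with $Y=Y_v$ maximal; its weight is at least $1/d$. The term $\omega=1$ gives a $b$ with $c_v(b)\geq Y/6.3$. So $pY/(6.3d)\leq\pi Y/3+\log p+5$. Since $p/d>10\sqrt p$ and $Y\geq\sqrt3/2$, this is false for $p>6400$.

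Thus some place $v$ is wide, and in particular $j$ is not integral. The parameter $u$ lies in an extension of $K_v$ of degree at most $2$, so $p$ divides $\operatorname{ord}_v(j)$. The weighted contribution of $h_v$ is therefore at least $(p\log2)/d$. With $b=b_v$, inequality \eqref{fourier} and Lemma \ref{elementary} give
\[ 0.175\,p^{3/2}<\frac{p^2\log2}{4\pi^2d}\leq\frac{1.01h+23}{6}+\log p+5 . \]
Hence $h\geq p^{3/2}$.
\end{proof}

In particular $E$ has no complex multiplication. From Proposition \ref{large}, inequality \eqref{kappa} and Proposition \ref{pairing} c) we get
\begin{equation}\label{sizes}
\log p\leq\frac{h}{58000},\qquad\kappa\leq\frac{2.03\,h}{p},\qquad 0<h\leq6.02\,\alpha .
\end{equation}

\section{Pairs of conjugates}\label{sec:pairs}

Fix two of the conjugates, possibly equal, and call them $x=(E,P)$ and $y=(E',P')$. For a non-cuspidal point $z$ put
\[ \beta(z)=\frac{1.01\,(h(z)+h)+80\log p}{n}. \]
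By Proposition \ref{pairing} b), $\beta(z)-\pair zy\geq0$ whenever $z\neq y$. Counting points with multiplicity, define
\[ u_\nu=\sum_{z\in T_\nu x,\ z\neq y}\big(\beta(z)-\pair zy\big)\geq0 . \]
Let $R=\frac38\sqrt p$. The aim of this section is the following estimate.

\begin{proposition}\label{key}
We have $\displaystyle\sum_{\nu<R}\Big(\frac1\nu-\frac1R\Big)u_\nu\leq\frac{0.8\,h}{\sqrt p}$.
\end{proposition}

Let $m$ be the largest even integer with $m\leq0.6\sqrt p$. Then $m-1\geq0.56\sqrt p>R$. We call the pair $(x,y)$ \emph{special} if there are an elliptic curve $B$, a point $Q\in B$ of order $p$, and isogenies $\pi_1\colon B\to E$ and $\pi_2\colon B\to E'$ of degrees $n_1,n_2\leq m$, such that $\pi_1Q=P$ and $\pi_2Q=P'$. For instance, $(x,x)$ is special.

\subsection{Special pairs}
For these pairs the points of $T_\nu x$ can only come close to $y$ near the cusps.

\begin{lemma}\label{special}
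Suppose that $(x,y)$ is special. Let $\nu<R$ and $z\in T_\nu x$ with $z\neq y$. Then
\[ \sum_vi_v(z,y)\leq\kappa+20+\tfrac34\log p+\log h . \]
\end{lemma}
\begin{proof}
Write $z=(E'',\psi Q)$, where $\psi\colon B\to E''$ has degree $N=\nu n_1$. Let $v$ be finite, of residue characteristic $\ell$. Put $\delta_\ell=(\log\ell)/(\ell-1)$ if $\ell\mid pNn_2$, and $\delta_\ell=0$ otherwise. We claim that
\begin{equation}\label{finite}
i_v(z,y)\leq\kappa_v(y)+\delta_\ell .
\end{equation}

Suppose first that $z$ and $y$ reduce to the same cusp, with parameters $s$ and $s'$. If $|s|_v\neq|s'|_v$, the claim is clear. Otherwise, the isogeny $\pi_2\widehat\psi$ gives a relation $q^a=q'^b$ between the Tate parameters, with $ab=Nn_2$. Since $|q|_v=|q'|_v$, we have $a=b$. So $s/s'$ is a nontrivial root of unity of order dividing $pNn_2$, and \eqref{finite} follows.

Suppose next that the curves have good reduction and that $i_v(z,y)>\delta_\ell$. There is then an isomorphism $\gamma$ from $z$ to $y$ modulo an ideal $\mathfrak b$ with $-\log|\mathfrak b|_v>\delta_\ell$. On the special fibre, $\gamma\psi-\pi_2$ kills the point $Q$ of order $p$. Its degree is at most $m(\sqrt\nu+1)^2<p$, so it is zero. By rigidity it is zero modulo $\mathfrak b$. Hence $\pi_2\widehat\psi\equiv N\gamma\pmod{\mathfrak b}$. Reduction modulo $\mathfrak b$ is injective on $N$-torsion \cite[IV.6.1]{Silverman1}, so $\pi_2\widehat\psi$ kills $E''[N]$. Thus $\pi_2\widehat\psi=N\gamma'$ for an isomorphism $\gamma'$, and $\gamma'\psi=\pi_2$. This gives $z=y$, a contradiction. We have proved \eqref{finite}.

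Since $pNn_2\leq p^{5/2}$, treating the primes $\ell\leq7$ separately gives $\sum_\ell\delta_\ell\leq2+\frac14\log p$.

Now let $v$ be infinite, and suppose that the distance $\rho$ from $z$ to $y$ is at most $1$. Scale all period lattices to have covolume $1$. There is an orientation-preserving real-linear isomorphism $\gamma$ from the lattice of $E''$ to that of $E'$ that sends $\psi Q$ to $P'$ and has singular values $e^{\pm\rho/2}$. The map $\gamma\psi-\pi_2$ kills $Q$, so its determinant is divisible by $p$. This determinant has absolute value at most $m(\sqrt{e\nu}+1)^2<0.76p$, so it vanishes. Hence $M=\gamma\psi\pi_2^{-1}$ has eigenvalues $1$ and $N/n_2$. The ratio of its singular values is $e^\rho$.

If $N\neq n_2$, then $e^\rho\geq1+1/m$, so $\rho\geq1/\sqrt p$. If $N=n_2$, then $M$ is unipotent, and $M\neq1$ because $\rho>0$. So $n_2(M-1)$ is a nonzero nilpotent endomorphism of the lattice of $E'$. Its norm is at least the squared length $1/Y_v$ of a shortest vector of that lattice. Thus $2\sinh(\rho/2)=\|M-1\|\geq1/(mY_v)$.

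In all cases, including $\rho>1$, Lemma \ref{elementary} now gives $\log^+(1/\rho)\leq\frac12\log p+\log h_v(y)$. By Lemma \ref{green},
\[ i_v(z,y)\leq\kappa_v(y)+18+\tfrac12\log p+\log h_v(y). \]
Sum over all places and use the concavity of the logarithm.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key} for special pairs]
Let $z$ be as in Lemma \ref{special}. Proposition \ref{pairing} a) gives $-\pair zy\leq\sum_vi_v(z,y)$. By \eqref{isog} and \eqref{sizes} we have $\beta(z)\leq0.001h/p$. Since $h\geq p^{3/2}$,
\[ 20+\tfrac34\log p+\log h\leq\frac{20+2.25\log p}{\sqrt p}\cdot\frac hp\leq\frac{0.5\,h}{p}. \]
Together with the bound for $\kappa$ in \eqref{sizes}, this gives $u_\nu\leq2.54\,\sigma(\nu)h/p$. Finally,
\[ \sum_{\nu<R}\sigma(\nu)\Big(\frac1\nu-\frac1R\Big)=\frac1R\int_0^R\sum_{\nu\leq u}\frac{\sigma(\nu)}{\nu}\,du\leq\frac{\pi^2R}{12}, \]
and $2.54\cdot\frac38\cdot\frac{\pi^2}{12}<0.79$.
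\end{proof}

\subsection{A determinant of theta functions}
For the rest of this section the pair $(x,y)$ is not special. We will construct a function on $X$ of controlled height that vanishes to high order on the divisors $T_\nu x$ but not at $y$. Fix an embedding $\Qbar\subset\C$, and let $\tau_x,\tau_y\in\HH$ represent $x$ and $y$.

\begin{lemma}\label{zero}
Let $\mathcal L$ be the exterior product of line bundles of degree $m$ on $E$ and $E'$. No nonzero section of $\mathcal L$ vanishes on the whole group $\Sigma$ generated by $(P,P')$.
\end{lemma}
\begin{proof}
We have $\mathcal L^2=2m^2\leq0.72p$. If there were such a section, its divisor would have an irreducible component $Z$ containing $k\geq p\,(\mathcal L\cdot Z)/\mathcal L^2$ points of $\Sigma$. In particular $k\geq m$.

Suppose that $Z$ is not stable under $\Sigma$. It is then distinct from each of its $p-1$ nontrivial translates. Counting intersections and applying the Hodge index theorem gives
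\[ k(k-1)\leq(p-1)Z^2\leq p\,\frac{(\mathcal L\cdot Z)^2}{\mathcal L^2}\leq\frac{k^2\mathcal L^2}{p}\leq0.72k^2, \]
which is absurd.

So $Z$ is pulled back from $(E\times E')/\Sigma$, and $p$ divides $Z^2$. Effective divisors on an abelian surface are nef, so $0\leq Z^2\leq\mathcal L^2<p$. Hence $Z^2=0$, and $Z$ is an elliptic subgroup containing $\Sigma$. Its two projections are nonconstant and have degree at most $m$. This makes the pair special.
\end{proof}

For $i\in\Z/m\Z$ put
\[ \vartheta_i(\tau,z)=\sum_{k\in i/m+\Z}e\big(mk^2\tau/2+mkz\big). \]
These functions form a basis of the sections of a line bundle of degree $m$ on $\C/\Lambda_\tau$. They satisfy the heat equation $\partial_z^2\vartheta_i=4\pi im\,\partial_\tau\vartheta_i$. For $a\in\Z/p\Z$ let
\[ F_{i,a}(\tau)=\sqrt m\,\vartheta_i(\tau,a/p)/\eta(\tau). \]

\begin{lemma}\label{entries}
For $\gamma\in\SL_2(\Z)$, the function $F_{i,a}(\gamma\tau)$ has an expansion in $q$ with algebraic coefficients and order at least $-1/24$. If $j(\tau)$ is algebraic, then so is $F_{i,a}(\tau)$. With $h_v$ the local heights of $\C/\Lambda_\tau$, it satisfies
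\[ 24\log|F_{i,a}(\tau)|_v\leq\begin{cases}h_v&\text{if $v$ is finite},\\1.01h_v+10\log p&\text{if $v$ is infinite}.\end{cases} \]
\end{lemma}
\begin{proof}
For $r,s\in\Q$ let $\theta_{r,s}(\tau)=\sum_{u\in r+\Z}e(u^2\tau/2+us)$. Consider the functions
\[ \zeta\sqrt k\;\theta_{r,s}\Big(\frac{k\tau+l}{k'}\Big)\Big/\eta(\tau), \]
where $k,k'$ are positive integers with $kk'=m$, $l\in\Z$, and $\zeta$ is a root of unity. The $F_{i,a}$ are among them. They are modular functions of finite level, whose coefficients are cyclotomic integers and whose order in $q$ is at least $-1/24$. By the transformation law of the $\theta_{r,s}$, the family is stable under $\SL_2(\Z)$. It is also stable under Galois conjugation of the coefficients.

Hence $F_{i,a}$ is a root of a polynomial $Z^N+c_1Z^{N-1}+\dots+c_N$ all of whose roots belong to the family, where $c_u\in\Z[j]$ and $\deg c_u\leq u/24$. This proves the algebraicity and the bound at finite places.

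At an infinite place, the number $F_{i,a}(\tau)$ is the value of some member of the family at the point of the fundamental domain attached to $v$. Since $|\theta_{r,s}(\tau)|\leq1+(\im\tau)^{-1/2}$, its absolute value is at most $2.08\sqrt m\,Y_v^{1/4}e^{h_v/24}$. Now apply Lemma \ref{elementary}.
\end{proof}

By Lemma \ref{zero} there is a set $A\subset\Z/p\Z$ with $m^2$ elements such that the determinant
\[ \Psi(\tau,\tau')=\det\big(F_{i,a}(\tau)\,F_{i',a}(\tau')\big)_{(i,i')\in(\Z/m\Z)^2,\ a\in A} \]
is nonzero at $(\tau_x,\tau_y)$. For $k$ prime to $p$, let $\Psi_k$ be the same determinant with $F_{i',ka}(\tau')$ in place of $F_{i',a}(\tau')$.

Let $\gamma\in\Gamma_0(p)$ have lower right entry $k$. Since $m$ is even, the transformation laws in \cite[Section 5]{EZ} apply. They show that the vector $(F_{i,a}(\gamma\tau'))_i$ is obtained from $(F_{i,ka}(\tau'))_i$ by applying a unitary matrix independent of $a$ and multiplying by a root of unity. Hence
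\begin{equation}\label{invariance}
|\Psi(\tau,\gamma\tau')|=|\Psi_k(\tau,\tau')| .
\end{equation}
In particular, some power $\Psi(\tau_x,\cdot)^M$ is a rational function on $X$. Let $V$ be the divisor of zeros of $\Psi(\tau_x,\cdot)$ on $\Gamma\backslash\HH$. It is effective and does not contain $y$. A multiple of it is linearly equivalent to a cuspidal divisor, so
\begin{equation}\label{principal}
\pair Vy=0 .
\end{equation}

\begin{lemma}\label{order}
We have $\displaystyle V\geq\sum_{\nu<R}\frac{m^2}{2}\Big(\frac m{1+\nu}-1\Big)T_\nu x$.
\end{lemma}
\begin{proof}
Two isogenies of degree less than $R$ from $E$ to the same curve that agree on $P$ are equal, because their difference has degree less than $4R<p$. So the points of $\sum_{\nu<R}T_\nu x$ are distinct, and we can treat each one separately.

Such a point is $(\C/\Lambda_{\tau'},k/p)$ with $\tau'=(k\tau_x+l)/k'$ and $kk'=\nu$. By \eqref{invariance}, it is enough to bound from below the order of vanishing of $\Psi_k$ along the curve $k'\tau'=k\tau+l$ in $\HH\times\HH$.

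Fix any point $(\tau_0,\tau_0')$ of this curve. The line $z'=kz$ maps onto an elliptic curve $B$ in $\C/\Lambda_{\tau_0}\times\C/\Lambda_{\tau'_0}$, namely the graph of an isogeny of degree $\nu$. Consider the $m^2$-dimensional space of functions
\[ s=\sum_{i,i'}c_{i,i'}\,\vartheta_i(\tau,z)\,\vartheta_{i'}(\tau',z'),\qquad c_{i,i'}\in\C . \]
Let $H_u$ be the subspace of those that vanish to order at least $u$ along $B$ when $(\tau,\tau')=(\tau_0,\tau_0')$. The line bundle has degree $m(1+\nu)$ on $B$, and the normal bundle of $B$ is trivial. So $\dim H_u\geq m^2-um(1+\nu)$.

The vector field $\partial=\partial_\tau-k^2\partial_{\tau'}$ is transversal to our curve. By the heat equation,
\[ 4\pi im\,\partial s=(\partial_z+k\partial_{z'})(\partial_z-k\partial_{z'})s . \]
The first factor is tangent to the line $z'=kz$, so $\partial$ lowers the order of vanishing along this line by at most one. For $s\in H_u$ and every integer $a$ it follows that
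\[ s(\tau_0+\epsilon,\ \tau_0'-k^2\epsilon;\ a/p,\ ka/p)=O(\epsilon^u). \]
Compute the determinant in a basis adapted to the $H_u$. Then $\Psi_k(\tau_0+\epsilon,\tau'_0-k^2\epsilon)$ vanishes at $\epsilon=0$ to order at least
\[ \sum_{u\geq1}\max\big(0,\,m^2-um(1+\nu)\big)\geq\frac{m^2}{2}\Big(\frac m{1+\nu}-1\Big). \]
This holds at every point of the curve, which proves the lemma.
\end{proof}

\begin{lemma}\label{heightV}
We have $\sum_{z\in V}\beta(z)\leq0.085\,m^2h$.
\end{lemma}
\begin{proof}
The norm of $\Psi(\tau_x,\cdot)^M$ to the $j$-line is a polynomial $\Phi\in\Qbar[j]$ with divisor of zeros $M\,j_*V$. It is a product of $Mn$ determinants $\Psi(\tau_x,\gamma\tau')$. By Lemma \ref{entries} its degree is at most $Mnm^2/24$. So $\deg V\leq nm^2/24$.

Let $b$ be a root of unity. A curve with $j$-invariant $b$ has $h_v=0$ at finite places and $h_v\leq9$ at infinite places. Lemma \ref{entries} and Hadamard's inequality give
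\[ \log|\Phi(b)|_v\leq\frac{Mnm^2}{24}\cdot\begin{cases}h_v(x)&\text{if $v$ is finite},\\1.01h_v(x)+32\log p&\text{if $v$ is infinite}.\end{cases} \]
As $b$ is arbitrary, the same bounds hold for the logarithms of the Gauss norms and Mahler measures of $\Phi$. Their sum over $v$ is the sum of the Weil heights of the roots of $\Phi$. With Lemma \ref{elementary} we obtain
\[ \sum_{z\in V}h(z)\leq\frac{nm^2}{24}\,(1.01h+34\log p). \]
Therefore $\sum_{z\in V}\beta(z)\leq\frac{m^2}{24}(2.031h+115\log p)$, and \eqref{sizes} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key} for the other pairs]
Every term of the sum $\sum_{z\in V}(\beta(z)-\pair zy)$ is nonnegative. By \eqref{principal} and Lemma \ref{heightV}, the sum is at most $0.085m^2h$. So Lemma \ref{order} gives
\[ \sum_{\nu<R}\Big(\frac m{1+\nu}-1\Big)u_\nu\leq0.17h . \]
For $1\leq\nu<R$ we have
\[ \frac1\nu-\frac1R\leq\frac{m-1-\nu}{\nu(m-1)}\leq\frac2{m-1}\Big(\frac m{1+\nu}-1\Big). \]
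The sum in the proposition is therefore at most $0.34h/(m-1)\leq0.61h/\sqrt p$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $p>100d^2$. Replacing $K$ by the residue field of the corresponding point of $X_1(p)$ can only decrease $d$. By Theorem \ref{small} we then have $d\geq8$, so \eqref{assume} holds.

Fix a pair of conjugates $(x,y)$ as in Section \ref{sec:pairs}. Let $m_\nu$ be the multiplicity of $y$ in $T_\nu x$. Let $b_\nu\geq0$ be the sum of $\beta(z)$ over the other points $z$ of $T_\nu x$. Then
\[ \pair{T_\nu x}{y}=m_\nu\alpha+b_\nu-u_\nu . \]
These numbers are the coefficients of a cusp form in $S_2(\Gamma)$. By Lemma \ref{summation},
\[ \sum_\nu W(\nu)u_\nu=\sum_\nu W(\nu)b_\nu+\alpha\sum_\nu W(\nu)m_\nu . \]
The same lemma, together with \eqref{isog} and \eqref{sizes}, gives
\[ \sum_\nu W(\nu)b_\nu\leq\frac{p^2}{3\pi^2n}\,(2.02h+111\log p)\leq0.137h . \]

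Since $E$ has no complex multiplication, $\operatorname{Hom}(E,E')$ is generated by one element $\phi$, possibly zero. The occurrences of $y$ in the divisors $T_\nu x$ correspond to the integers $k\geq1$ with $k\phi(P)=\pm P'$, and then $\nu=k^2\deg\phi$. At most one such $k$ is smaller than $p/2$. By \eqref{decay}, the others contribute less than $0.001$ to $\sum W(\nu)m_\nu$. Hence
\[ \sum_\nu W(\nu)u_\nu\leq0.137h+1.001\alpha . \]

We now use $0\leq W\leq1$, $u_\nu\geq0$, Proposition \ref{key} and $h\leq6.02\alpha$. They give
\begin{align*}
\sum_\nu\frac{W(\nu)}{\nu}u_\nu&\leq\sum_{\nu<R}\Big(\frac1\nu-\frac1R\Big)u_\nu+\frac1R\sum_\nu W(\nu)u_\nu\\
&\leq\frac{0.8h+\frac83(0.137h+1.001\alpha)}{\sqrt p}\leq\frac{9.7\,\alpha}{\sqrt p}.
\end{align*}
Therefore
\[ \sum_\nu\frac{W(\nu)}{\nu}\pair{T_\nu x}{y}\geq0.998\,m_1\alpha-\frac{9.7\,\alpha}{\sqrt p}, \]
where $m_1=1$ if $x=y$ and $m_1=0$ otherwise.

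Sum this over all $d^2$ pairs, and put $D=x_1+\dots+x_d$. By Lemma \ref{summation} the left-hand sides add up to $L(F_D,1)$, which is zero by Corollary \ref{vanishing}. Since $\alpha>0$, we get $0.998\leq9.7d/\sqrt p$. But $d/\sqrt p<1/10$, which is a contradiction.
\end{proof}

\section{Number fields of degree at most 44}\label{sec:44}

\begin{proof}[Proof of Corollary \ref{cor44}]
Let $d\leq44$ and $p\in S(d)$. Suppose that $p\geq41\sqrt d$ and $p\notin\mathcal E$. By Theorem \ref{main} we have $p\leq193\,600$. By the definition of $\mathcal E$, every newform of weight $2$ and level $p$ with nontrivial character then has $L(f,1)\neq0$.

Let $a$ generate $(\Z/p\Z)^\times$. Theorem \ref{kato} shows that $(\langle a\rangle-1)J_1(p)(\Q)$ is finite. Moreover $p^2-1\geq1680d$, so Proposition \ref{global} applies. The divisor of degree $d$ attached to the torsion point is therefore a sum of orbits of the full diamond group. The stabilizer of a non-cuspidal point has order at most $3$, so each orbit has at least $(p-1)/6$ elements. Hence $p\leq6d+1$. But $6d+1<41\sqrt d$ for $1\leq d\leq44$, which is a contradiction.
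\end{proof}

\end{document}
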